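# Learning Latent Positions at Bounded Degree, Down to the Percolation Threshold

Claude

*Autonomous unpublished manuscript*

**Abstract.** Guarantees for estimating the positions in a latent position network model usually require the degrees to grow with the network. We study the sparsest projective models of Spencer and Shalizi, in which the expected degree stays bounded, and determine how many of the $n$ nodes can be located and how accurately. The latent dimension is $d\ge2$. The link function is any non-increasing function with faster than polynomial decay, such as a logistic, Gaussian or indicator link. Below the percolation threshold, no estimator locates a positive fraction of the nodes, even to within $o(n^{1/d})$. At every intensity above the threshold, we locate all but an arbitrarily small fraction of the giant component, up to a single isometry, with error $O(1)$ if $d\ge3$ and $O(\sqrt{\log n})$ if $d=2$. We prove that neither the fraction nor the order of the error can be improved.

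## 1 Introduction

A latent position model (LPM) places the nodes of a network in a Euclidean space and joins two nodes with a probability that decreases with their distance [15]. Much of its appeal is that the fitted positions form a map of the network. One would like to know when this map can be trusted.

In many networks the degrees stay moderate however large the network becomes. Spencer and Shalizi [26] built LPMs for such data. Their rectangular LPMs are projective and have of order $n^{2-p}$ edges, for any chosen $p\in[0,1]$. They proved that the positions are learnable for certain polynomially decaying links, over a range of $p$ that fills $[0,1/2)$ as the dimension grows. Their guarantee thus needs degrees larger than $\sqrt n$. It does not cover sparse rectangular LPMs with the exponentially decaying links used in practice.

At the endpoint $p=1$ the expected degree is bounded. A typical node has a handful of neighbors, so its position cannot be estimated consistently. Edges have length of order one while the network has width of order $n^{1/d}$, so any map must be assembled from long chains of very noisy local information. Three questions arise.

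1. How large must the average degree be before a map can be recovered?
2. How many of the nodes can be placed on it?
3. How quickly does the error accumulate as the network grows?

We answer all three for light-tailed links. Recovery becomes possible at the percolation threshold. The fraction of nodes that can be placed is the density of the giant component. In dimension three or more, the error does not accumulate at all: nodes are located to within a bounded multiple of the typical edge length. In the plane the optimal error is of order $\sqrt{\log n}$.

Our estimator starts from graph distances and refines a table of estimated distances over a sequence of growing scales. At each scale, an exact linear identity splits the error into a displacement of the nodes and a smooth distortion of lengths. Isotropy makes the mean distortion a pure dilation, which can be subtracted, and the rest averages out. The planar lower bound comes from a deformation of the positions that leaves the graph unchanged.

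Section 2 describes the model and the geometry of its giant component. Section 3 constructs the estimator. Section 4 reviews earlier work and states the main results, Theorems 1 and 2. Section 5 makes comparisons and discusses limitations. Appendix A contains the proofs.

## 2 BACKGROUND

### 2.1 Bounded-Degree Latent Position Models

Fix $d\ge2$, an intensity $\lambda>0$, and a non-increasing link function $K:[0,\infty)\to[0,1]$. We assume throughout that
$$K(t)>0\text{ for some }t>0,\qquad K(t)=O(t^{-A})\text{ as }t\to\infty,\text{ for every }A. \tag{1}$$
No smoothness is required. Examples are the link $\operatorname{expit}(\alpha-t)$ of [15], the Gaussian link, and the indicator link $1\{t\le1\}$ of random geometric graphs.

Let $(Z_v)$ be a Poisson process of intensity $\lambda$ on $\mathbb R^d$. Join each pair $u,v$ independently with probability $K(|Z_u-Z_v|)$. The resulting graph $G$ is the random connection model [23]. Write $Q(t)=[-t,t]^d$, and $B(x,t)$ for a Euclidean ball.

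We observe the adjacency matrix $Y^n$ of the first $n$ nodes covered by the growing cubes $Q(t)$, listed in uniformly random order. Up to a change of length unit, this is the rectangular LPM of [26] with $p=1$ and with the arrival order hidden. Let $L_n$ be the value of $t$ at which the next node arrives. Given $L_n$, the positions $Z_1,\dots,Z_n$ are independent and uniform on $Q(L_n)$. Also $L_n/\bar L_n\to1$ almost surely, where $\bar L_n=\frac12(n/\lambda)^{1/d}$.

### 2.2 Percolation

Let $\theta=\theta(\lambda)$ be the probability that a node added at the origin lies in an infinite component. There is a threshold $\lambda_c\in(0,\infty)$ such that $\theta=0$ for $\lambda<\lambda_c$ and $\theta>0$ for $\lambda>\lambda_c$. In the second case $G$ has exactly one infinite component $\mathcal C_\infty$ [23, Chapter 6]. By the ergodic theorem, it contains $(\theta+o(1))n$ of the observed nodes.

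Events indexed by $t$ hold *with overwhelming probability* (w.o.p.) if they fail with probability $O(t^{-A})$ for every $A$.

**Proposition 1.** *Let $\lambda>\lambda_c$. W.o.p. as $t\to\infty$, the cube $Q(t)$ contains a node of $\mathcal C_\infty$, and all nodes of $Q(t)$ whose components leave $Q(2t)$ are connected to one another inside $Q(2t)$.*

*Proof.* See §A.2.1.

### 2.3 Graph Distances

Let $d_G$ be the graph distance in $G$. A multiple of it gives a crude but very reliable estimate of latent distance.

**Proposition 2.** *Let $\lambda>\lambda_c$. There is $\mu\in(0,\infty)$ such that $\hat\delta=d_G/\mu$ has the following property. For each fixed $C$, w.o.p. as $R\to\infty$,*
$$\big|\hat\delta(u,v)-|Z_u-Z_v|\big|\le R^{2/3}$$
*for all $u,v\in\mathcal C_\infty$ with $|Z_u|\le R^2$ and $\min\{\hat\delta(u,v),|Z_u-Z_v|\}\le CR$.*

*Proof.* See §A.2.2.

Across the whole window, this error is a power of $n$. The next section removes that power.

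## 3 NEW ESTIMATOR

A *table* is a symmetric real function on a set of pairs of nodes, vanishing on the diagonal. For a configuration $y=(y_v)$ in $\mathbb R^d$, let $D^y(u,v)=|y_u-y_v|^2$. Each node receives an independent uniform mark, and all ties are broken by marks, so no step depends on node labels. The model $(d,\lambda,K)$ is known, and $\lambda>\lambda_c$.

### 3.1 Charts

A table of short distances can be turned into coordinates, which we call a *chart*. The following is a form of sequential lateration; compare [3].

**Lemma 1.** *There are $c_0,C_0>0$ depending only on $d$, and a polynomial-time procedure, with the following property. Let $\Omega$ be a convex body of diameter $MR$, with $M\ge1$, containing a ball of radius $MR/(4d)$. Let $(X_v)$ be a finite configuration within Hausdorff distance $c_0R$ of $\Omega$. The procedure is given numbers $\hat\delta(u,v)$ within $c_0R$ of $|X_u-X_v|$ for all pairs. It is also given a table $D$ on the pairs with $\hat\delta\le R$, satisfying $|D-D^X|\le E\le c_0M^{-C_0}R^2$. It returns $y$ such that, for some isometry $\iota$,*
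$$\max_v|\iota y_v-X_v|\le C_0M^{C_0}E/R.$$

*Proof.* See §A.1.1.

### 3.2 A Linear Reconstruction Formula

Charts amplify errors, so we use them only as points at which to linearize. Let $\varphi$ be a smooth radial probability density, positive exactly on the open unit ball, and put $\varphi_r(x)=r^{-d}\varphi(x/r)$. Fix radii $r<s$ and a configuration $y$. The moving least squares weights [19] are
$$N_v(x)=\varphi_r(y_v-x)\,(1,0,\dots,0)A(x)^{-1}p_v(x),$$
where $p_v(x)$ is the column vector $(1,(y_v-x)/r)$ and $A(x)=\sum_v\varphi_r(y_v-x)p_v(x)p_v(x)^T$. Wherever $A(x)$ is invertible,
$$\sum_vN_v(x)=1,\qquad \sum_vN_v(x)y_v=x. \tag{2}$$

For a table $f$, put $\langle\alpha,\alpha'\rangle_f=-\frac12\sum_{v,w}\alpha_v\alpha'_wf(v,w)$. Define a symmetric matrix field and a vector at each node by
$$(S_yf)(x)_{ij}=\langle\partial_iN(x),\partial_jN(x)\rangle_f,\qquad (W_yf)(u)_i=\langle\partial_iN(y_u),1_u-N(y_u)\rangle_f .$$
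Here $1_u$ is the indicator vector of $u$. Both use only pairs with $|y_v-y_w|\le2r$.

For a smooth, compactly supported, radial probability density $\Phi$, let $\Gamma_\Phi$ be the compactly supported solution of $\Delta\Gamma_\Phi=\delta_0-\Phi$. With $\omega_d$ the area of the unit sphere,
$$\nabla\Gamma_\Phi(x)=\frac{x}{\omega_d|x|^d}\int_{|z|>|x|}\Phi(z)\,dz. \tag{3}$$
For a symmetric matrix field $S$, define
$$T_\Phi S(x)=\int\big(S-\tfrac12(\operatorname{tr}S)I\big)(x-z)\,\nabla\Gamma_\Phi(z)\,dz,$$
$$J_yS(u,v)=\int_0^1(y_u-y_v)^TS\big(y_v+t(y_u-y_v)\big)(y_u-y_v)\,dt.$$
Finally, put $U_u=W_yf(u)+T_{\varphi_s}S_yf(y_u)$ and
$$\Lambda_yf(u,v)=2(y_u-y_v)\cdot(U_u-U_v)+J_y(\varphi_s*S_yf)(u,v). \tag{4}$$
The operator $\Lambda_y$ computes first-order changes of long distances from those of short distances.

**Lemma 2.** *Suppose $f(v,w)=2(y_v-y_w)\cdot(\eta_v-\eta_w)$ for some vectors $(\eta_v)$. Then $\Lambda_yf(u,v)=f(u,v)$, provided $A(x)$ is invertible within distance $s$ of the segment $[y_u,y_v]$. Moreover, $S_yJ_yS=S$ and $W_yJ_yS=0$ for every constant symmetric matrix $S$.*

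*Proof.* See §A.1.2.

If $f$ is instead a table of errors, the first term in (4) is, to first order, the effect of moving each node $u$ by $U_u$. Only the second term distorts the geometry, and it has been averaged over balls of radius $s$.

### 3.3 Multiscale Distance Tables

Let $a>0$ be a sufficiently small constant depending only on $d$. For $R>1$, put
$$r=R^{1-a},\qquad R^+=R^{1+6a}.$$
We define a table $\hat D_R$ on the pairs with $\hat\delta\le R$. For $R\le2$ it is $\hat\delta^2$. If $R^+>2$, we obtain $\hat D_{R^+}(u,v)$ from $\hat D_R$ as follows, taking $u$ to be the node with the smaller mark.

- *Chart.* Apply the procedure of Lemma 1 to $\hat\delta$ and $\hat D_R$ on $\{w:\hat\delta(u,w)\le3R^+\}$, obtaining $y$.
- *Correction.* With radii $r$ and $s=R^+$, compute
$$\Psi(u,v)=(1-c_R)D^y(u,v)+\Lambda_y(\hat D_R-D^y)(u,v). \tag{5}$$
- *Safeguard.* Return $\Psi(u,v)$ if it is defined and lies within $(R^+)^{7/4}$ of $\hat\delta(u,v)^2$. Otherwise return $\hat\delta(u,v)^2$.

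The deterministic number $c_R$ is the mean dilation of $\hat D_R$. It is defined in (12) and depends only on $R$ and the model. Summing over scales shows that $\hat D_R(u,v)$ is determined by the marked graph within $O(R)$ steps of $u$.

### 3.4 Assembling the Map

Fix $\epsilon\in(0,1)$ and put $\epsilon_1=\epsilon/(2d)$. Let $\hat\delta_n$ be the graph distance in $Y^n$ divided by $\mu$. We discard nodes in small components and near the boundary by keeping only
$$\mathcal B=\Big\{u:\ \#\{v:\hat\delta_n(u,v)\le\epsilon_1\bar L_n\}\ge\tfrac34\lambda\theta\,|B(0,\epsilon_1\bar L_n)|\Big\}.$$
A similar test for interior nodes appears in [6]. Take $R=\epsilon_2\bar L_n$, where $\epsilon_2>0$ is a sufficiently small constant depending on $\epsilon$ and the model. Compute $\hat D_R$ from $Y^n$, and apply Lemma 1 to $\hat\delta_n$ and $\hat D_R$ on $\mathcal B$. The resulting chart is $(\hat Z_i)_{i\in\mathcal B}$. Set $\hat Z_i=0$ for the other nodes, and for all nodes if the procedure fails.

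## 4 LEARNABILITY

### 4.1 Preliminaries

Learnability in [26] means that the mean squared error tends to zero after alignment by an isometry. At bounded degree we instead record how many nodes are located at a given resolution $s$:
$$\operatorname{Acc}(\hat Z,s)=\max_\iota\frac1n\#\{i:|\iota\hat Z_i-Z_i|\le s\}.$$
The maximum is over isometries of $\mathbb R^d$, and one isometry must serve for all nodes. We say that a fraction $\alpha$ is *learnable at resolution $s_n$* if some possibly randomized estimator has $\operatorname{Acc}(\hat Z,s_n)\ge\alpha-o_P(1)$. The resolutions of interest are $o(n^{1/d})$, smaller than the window. The critical resolution will be $\sigma(n)$, where
$$\sigma(t)=\sqrt{\log(2t)}\ \text{ if }d=2,\qquad \sigma(t)=1\ \text{ if }d\ge3.$$

### 4.2 Related Work on Learnability

Likelihood methods are analyzed in [21, 26]. Estimators based on graph distances and common neighbors are studied in [2, 8, 6]. For example, Dani, Díaz, Hayes and Moore [6] treat planar random geometric graphs of unit intensity and radius $n^\alpha$. They obtain maximal error $O(n^{1/2-4\alpha/3})$ for $0<\alpha<3/8$. Huang, Jiradilok and Mossel [17, 18] estimate distances on unknown manifolds. These recovery guarantees all concern graphs with diverging degrees.

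At bounded degree, Dubin, Gorski and Michelen [9] study the indicator link on compact manifolds. They show that the graph metric of the giant component captures the macroscopic geometry throughout the supercritical phase. Proposition 2 is a statement of this kind, and it is the starting point of our construction. The closest results at the scale $\sigma(n)$ come from homogenization [4, 7], and we discuss them in §5.1.

### 4.3 Learnability Results

The main estimate says that $\hat D_R$ is very nearly the exact distance table of a slightly displaced configuration. We write $\|\cdot\|_q$ for the $L^q$ norm of a random variable, and set an empty maximum to zero.

**Lemma 3.** *Let $\lambda>\lambda_c$. There are random vectors $\xi_R(v)$ such that, for all $q\ge2$, $R>1$ and $x\in\mathbb R^d$,*
$$\Big\|\max_{v\in\mathcal C_\infty\cap B(x,1)}|\xi_R(v)|\Big\|_q\le C_q\,\sigma(R). \tag{6}$$
*Moreover, for each fixed $C$,*
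$$\max\big|\hat D_R(u,v)-D^{Z+\xi_R}(u,v)\big|=O_P(R^{2-d/2}), \tag{7}$$
*where the maximum is over $u,v\in\mathcal C_\infty\cap B(0,CR)$ with $\hat\delta(u,v)\le R$.*

*Proof.* See §A.3.1.

**Theorem 1.** *Let $d\ge2$, let $K$ satisfy (1), and let $\lambda>\lambda_c$. For every $\epsilon\in(0,1)$, the estimator of §3.4 has $|\mathcal B|\ge(\theta-\epsilon)n$ with probability tending to one. There is a random isometry $\iota$ such that, for every $q\ge2$,*
$$\Big(\frac1n\sum_{i\in\mathcal B}|\iota\hat Z_i-Z_i|^q\Big)^{1/q}=\begin{cases}O_P(\sqrt{\log n}),&d=2,\\ O_P(1),&d\ge3.\end{cases}$$
*In particular, the largest error on $\mathcal B$ is $O_P(n^\gamma)$ for every $\gamma>0$.*

*Proof.* See §A.3.2.

The set $\mathcal B$ is computed from the data, so the estimator reports which nodes it has located. Both its size and the order of the error are optimal.

**Theorem 2.** *Let $d\ge2$, let $K$ satisfy (1), and let $\lambda>0$. Every estimator satisfies the following.*

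1. *If $s_n=o(n^{1/d})$, then $\operatorname{Acc}(\hat Z,s_n)\le\theta+o_P(1)$.*
2. *If $s_n=o(\sigma(n))$, then $\operatorname{Acc}(\hat Z,s_n)\to0$ in probability.*

*Proof.* See §A.4.

**Corollary 1.** *Let $\lambda\ne\lambda_c$ and $s_n=o(n^{1/d})$. The largest fraction learnable at resolution $s_n$ is $\theta(\lambda)$ if $s_n/\sigma(n)\to\infty$. It is zero if $s_n/\sigma(n)\to0$.*

*Proof.* Theorem 2 gives the upper bounds. If $\lambda>\lambda_c$ and $s_n/\sigma(n)\to\infty$, Theorem 1 and Markov's inequality show that $\theta-\epsilon$ is learnable for every $\epsilon$. Let $\epsilon$ decrease to zero sufficiently slowly with $n$. ∎

## 5 COMPARISONS AND REMARKS

### 5.1 Comparison with Homogenization

The scale $\sigma$ also measures how far harmonic coordinates on a supercritical cluster lie from the Euclidean coordinates. Optimal estimates of this kind were proved by Dario [7] for lattice percolation, and by Armstrong and Venkatraman [4] for Poisson points with the indicator link. The latter also obtain optimal rates for Laplacian eigenvectors [5].

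Their work suggests a spectral route to Theorem 1 for the indicator link. However, their boundary value problems are posed using the true positions, and those theorems do not concern estimation from the adjacency matrix. The size of the harmonic corrector also gives no lower bound for other estimators. Our proof uses no homogenization theory and allows edges of unbounded length.

### 5.2 Comparison with Synchronization and Random Solids

In group synchronization on a grid, distant group elements can be related through noisy local comparisons when $d\ge3$ and the noise is small [1, 10]. There the grid is known and the comparisons are observed. Here both must be extracted from the graph, and the conclusion holds throughout the supercritical phase.

The posterior law of $Z$ given $Y^n$ resembles the equilibrium law of a randomly cross-linked material. Replica calculations for such materials predict that the gel fraction localizes at the percolation transition, with logarithmically divergent mean squared displacements in the plane [12, 13]. Corollary 1 is a rigorous statistical counterpart of this picture.

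### 5.3 Remarks

The estimator needs $\mu$, $\theta$ and the $O(\log\log n)$ constants $c_R$, none of which depend on the data. Given these numbers, it takes polynomially many arithmetic operations. Indeed, the proof is unaffected by an additional error of $R^{-d}$ in (5), holding w.o.p., so the integrals may be replaced by quadratures of polynomial size. We do not claim that the procedure is practical as it stands.

The results have three limitations. Condition (1) excludes polynomial tails, for which long edges can make graph distances uninformative. The constants in Theorem 1 depend on $\epsilon$, because a boundary layer is discarded. At $\lambda=\lambda_c$ we prove only Theorem 2, which settles that case whenever $\theta(\lambda_c)=0$.

## A Proofs of Results and Supporting Lemmas

### A.1 Intermediary Results

Constants $c,C$ may depend on the model and may change between lines. An *extra node* is a deterministic point added to the model, with independent edges drawn according to $K$. We use the Mecke formula and the Harris–FKG inequality [20]. For increasing events of the graph, the latter is applied first to the edges and then to the points. By the Mecke formula and (1), for every $A$ and all $\tau\ge1$,
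$$\mathbb P\big(\text{an edge longer than }\tau\text{ has an endpoint in }B(x,t)\big)\le C_At^d\tau^{-A}. \tag{8}$$

We also use two standard inequalities.

- *Marcinkiewicz–Zygmund.* For independent centered $F_i$ and $q\ge2$, we have $\|\sum F_i\|_q^2\le C_q\sum\|F_i\|_q^2$.
- *Talagrand* [27]. Let $f$ be a function on a product probability space. Suppose each $\omega$ has a set of at most $N$ coordinates such that $f(\omega')\le f(\omega)+bk$ whenever $\omega'$ differs from $\omega$ in $k$ coordinates of that set. Then $\mathbb P(|f-\operatorname{med}f|\ge t)\le4e^{-t^2/(4b^2N)}$.

Write $F_R\prec b_R$ if, for every $\gamma>0$, we have $|F_R|\le R^\gamma b_R$ w.o.p. For a stationary field, this refers to its supremum over a unit ball. For a function of nodes or pairs, it refers to the supremum over nodes of $\mathcal C_\infty$, with the first node in a unit ball. By a union bound, the estimate then holds over any ball whose radius is a fixed power of $R$.

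A translation-equivariant function $f(x)$ of the marked, embedded graph has *depth* $\ell$ if the following holds for every $\tau\ge1$. When no edge longer than $\tau$ has an endpoint in $B(x,\ell\tau)$, deleting nodes outside this ball does not change $f(x)$. Inspecting a Euclidean ball or a graph ball of radius $\ell$ has depth $\ell$. Depths add under composition.

**Lemma 4.** *Let $f_R$, $R>1$, be uniformly bounded, mean zero, symmetric matrix fields of depth $CR$, with $f_R\prec R^{-\beta}$. Let $s\ge R$. Let $\Phi$ be $\varphi_s$, or its convolution with a radial probability density supported in $B(0,Cs)$. For all $q\ge2$, $\gamma>0$ and $i\in\{0,1\}$,*
$$\Big\|\sup_{B(0,s)}|\nabla^i\Phi*f_R|\Big\|_q\le C_{q,\gamma}R^{d/2-\beta+\gamma}s^{-d/2-i}, \tag{9}$$
$$\Big\|\sup_{B(0,1)}|T_\Phi f_R|\Big\|_q\le C_{q,\gamma}R^{1-\beta+\gamma}\sigma(s). \tag{10}$$

*Proof.* We may assume $q>d$. We first show that, for deterministic $\psi\in L^1\cap L^2$,
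$$\|\psi*f_R(0)\|_q\le CR^{d/2-\beta+\gamma}\|\psi\|_{L^2}. \tag{11}$$
Suppose a centered stationary field $f(x)$ is determined by the graph inside $B(x,\ell)$. Split the integral over cubes of side $2\ell$, and group the cubes into $2^d$ classes of independent terms. Marcinkiewicz–Zygmund and Cauchy–Schwarz give $\|\psi*f(0)\|_q\le C\ell^{d/2}\|f(0)\|_q\|\psi\|_{L^2}$.

Now let $\tau_j=2^jR^{\gamma/d}$, and let $f^j(x)$ be $f_R(x)$ computed from the graph inside $B(x,CR\tau_j)$. By (8), $\|f^j(0)-f_R(0)\|_q\le C_A\tau_j^{-A}$ for every $A$. Also $\|f_R(0)\|_q\le CR^{-\beta+\gamma/2}$. Apply the preceding bound to the centered versions of $f^0$ and of each $f^{j+1}-f^j$. Summing gives (11).

Morrey's inequality bounds $\sup_{B(0,t)}|F|^q$ by a constant times the average of $|F|^q+t^q|\nabla F|^q$ over that ball. Together with (11) and $\|\nabla^i\Phi\|_{L^2}\le Cs^{-d/2-i}$ for $i\le2$, this proves (9).

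For (10), split $\nabla\Gamma_\Phi$ by a smooth cutoff between radii $R$ and $2R$. By (3), the inner part has $L^1$ norm at most $CR$, so it contributes at most $CR\sup_{B(0,3R)}|f_R|$. The outer part has $L^2$ norm at most $CR^{1-d/2}\sigma(s)$. Its gradient has $L^2$ norm at most $CR^{-d/2}$, since $|\nabla^2\Gamma_\Phi(x)|\le C(|x|^{-d}+\Phi(x))$. Apply (11) and Morrey's inequality to the outer part. ∎

#### A.1.1 Proof of Lemma 1

Put $\kappa=1/(40d)$, and let $R\le t\le2MR$. Call nodes $w_0,\dots,w_d$ a *$t$-frame* if all their pairwise values of $\hat\delta$ are within $3c_0R$ of $\kappa t$. By convexity, for every $x\in\Omega$ the set $\Omega\cap B(x,t/10)$ contains a ball of radius $\kappa t$. It therefore contains a regular simplex of side $\kappa t$.

If $\hat\delta(u,v)\le3t/2$, take $x$ near the midpoint of $X_u$ and $X_v$. For small $c_0$, this shows that some $t$-frame lies within $\hat\delta$-distance $t$ of both $u$ and $v$. The procedure finds one by search.

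Let $P$ have columns $X_{w_i}-X_{w_0}$. For any $t$-frame, the eigenvalues of $\mathsf G=P^TP$ lie in $[ct^2,Ct^2]$. Put $b(u,v)=P^T(X_u-X_v)$. By polarization, $\mathsf G$ and $b(u,v)$ are linear in the squared distances of pairs with $\hat\delta\le t$. Moreover,
$$D^X(u,v)=b(u,v)^T\mathsf G^{-1}b(u,v).$$
Substituting estimates turns a table of range $t$ and error $E_t\le ct^2$ into one of range $3t/2$ and error $CE_t$.

Starting from $t=R$, at most $\log_{3/2}(2M)$ rounds cover all pairs, with error at most $CM^CE$. Choose one frame at the final scale, and let $y_v$ be the plug-in estimate of $\mathsf G^{-1/2}b(v,w_0)$. The matrix $\mathsf G^{-1/2}P^T$ is orthogonal, and the plug-in error is at most $CM^CE/R$. ∎

#### A.1.2 Proof of Lemma 2

If $\alpha$ and $\alpha'$ both sum to zero, expanding $f$ gives
$$\langle\alpha,\alpha'\rangle_f=\Big(\sum\alpha_vy_v\Big)\cdot\Big(\sum\alpha'_v\eta_v\Big)+\Big(\sum\alpha'_vy_v\Big)\cdot\Big(\sum\alpha_v\eta_v\Big).$$
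Put $F(x)=\sum_vN_v(x)\eta_v$. By (2),
$$S_yf=\nabla F+\nabla F^T,\qquad W_yf(u)=\eta_u-F(y_u).$$
The divergence of $S_yf-\frac12(\operatorname{tr}S_yf)I$ is $\Delta F$, so $T_{\varphi_s}S_yf=F-\varphi_s*F$. Thus $U_u=\eta_u-\varphi_s*F(y_u)$. By the fundamental theorem of calculus, the last term of (4) equals
$$2(y_u-y_v)\cdot\big(\varphi_s*F(y_u)-\varphi_s*F(y_v)\big).$$
The two terms of (4) therefore sum to $f(u,v)$. For the last assertion, take $\eta_v=Sy_v/2$. ∎

### A.2 Percolation Proofs

We use the dynamic renormalization of Grimmett and Marstrand [14]. As in Martineau and Tassion [22], uniqueness of the infinite component replaces their seeds. Penrose [24] adapted [14] to links of bounded support. We give the argument because our links may have unbounded support.

**Lemma 5.** *Let the intensity be $\lambda_1>\lambda_c$, and let $\gamma>0$. There is $m$ such that the following holds for all large $N$. Let $x_1,\dots,x_m$ be extra nodes, pairwise at least $1$ apart, with $0.8N\le|x_i-z|\le1.2N$. With probability at least $1-\gamma$, some $x_i$ is joined to a node in $B(z,N/10)$ by a path through Poisson points of $B(z,4N)$ whose edges have length at most $\sqrt N$.*

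*Proof.* Let $E_x$ be the event that the extra node $x$ has a neighbor in $\mathcal C_\infty$. It has probability $\theta(\lambda_1)>0$. Approximation by events depending on bounded regions shows that the covariance of $E_x$ and $E_{x'}$ tends to zero as $|x-x'|\to\infty$. By Chebyshev's inequality, we can fix $m$ so that $\mathbb P(\bigcup_iE_{x_i})\ge1-\gamma/2$ for every admissible choice of points.

It remains to show that the probability that $E_x$ occurs but $x$ has no path as required tends to zero uniformly. Take $x=0$ and $t=|z|$. Let $F(z)$ be the event that a path of Poisson points in $B(0,2t)$, with edges of length at most $\sqrt N$, joins $B(0,k)$ to $B(z,t/20)$.

Cover the annulus with radii $t$ and $1.01t$ by $J=J(d)$ balls $B(z_j,t/20)$ with $|z_j|=t$. The events $F(z_j)$ are increasing, and by isotropy each has the same probability as $F(z)$. Harris–FKG and (8) give
$$\mathbb P(F(z)^c)^J\le\mathbb P\big(\mathcal C_\infty\cap B(0,k)=\emptyset\big)+o(1).$$
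For fixed $k$, two further events have probability $1-o(1)$. First, every finite component meeting $B(0,k)$ lies in $B(0,\sqrt N/2)$. Second, by uniqueness, all nodes of $\mathcal C_\infty$ that lie in $B(0,k)$ or are adjacent to $0$ are connected inside $B(0,\sqrt N/2)$. On these events, $E_0\cap F(z)$ yields the required path. Let $N\to\infty$ and then $k\to\infty$. ∎

**Lemma 6.** *Let $\lambda>\lambda_c$. There are $c,w_0>0$ with the following property. Let $w\ge w_0$, and let $U$ be a box with all sides in $[w,w^3]$, or a shell $Q(t+w)\setminus Q(t)$ with $w\le t\le w^3$. With probability at least $c$, two given extra nodes $x,x'\in U$ are connected inside $U$ by edges of length at most $w_0$.*

*Proof.* Fix $\lambda_1\in(\lambda_c,\lambda)$ and put $\kappa=(\lambda-\lambda_1)/(9^d+2)$. Take $\gamma$ small, then $m$ from Lemma 5, then $N$ large. Delete all edges longer than $\sqrt N$. A *site* is a point $z\in N\mathbb Z^d$ with $z+Q(4N)\subset U$.

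By superposition, the Poisson process in $U$ contains the following independent processes: a base process of intensity $\lambda_1$; a reserve of intensity $\kappa$ on $B(z,4N)$ for each site $z$; and an initial and a final reserve of intensity $\kappa$ on $U$.

Let $z_0$ be a site nearest to $x$. Since $K$ is bounded below near zero, with probability bounded below the initial reserve provides a path from $x$ that has diameter at least $N$ and meets $B(z_0,N/10)$. Condition on such a path. Let $\mathcal C$ consist of this path and all base points reachable from it through base points. Declare $z_0$ open.

While some untested site $z$ is a lattice neighbor of an open site, test it as follows. Add to $\mathcal C$ the points of the reserve of $z$ that are adjacent to $\mathcal C$. Then add all base points reachable from them through base points. Declare $z$ open if $\mathcal C$ now meets $B(z,N/10)$.

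Condition on the history before a test. Let $\psi(y)$ be the probability that an extra node at $y$ is adjacent to $\mathcal C$. The base points outside $\mathcal C$ form a Poisson process $\Pi$ of intensity $\lambda_1(1-\psi)$, whose mutual edges are unexamined. Given the graph on $\Pi$, let $\pi(y)$ be the probability that an extra node at $y$ lies in $B(z,N/10)$ or is joined to that ball through $\Pi$. With $\Sigma=\int_{B(z,4N)}\psi\pi$, the test fails with probability at most $\mathbb Ee^{-\kappa\Sigma}$.

For comparison, add to $\mathcal C$ a fresh process of intensity $\lambda_1$ on $U$. Its points not adjacent to $\mathcal C$ are distributed as $\Pi$. Those adjacent to $\mathcal C$ form an independent process of intensity $\lambda_1\psi$. The set $\mathcal C$ crosses the annulus with radii $N/10$ and $N/5$ around the neighboring open site, in steps of length at most $\sqrt N$. It therefore contains $m$ points to which Lemma 5 applies.

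Considering the last neighbor of $\mathcal C$ on the path in that lemma gives $\mathbb Ee^{-\lambda_1\Sigma}\le\gamma$. By Jensen's inequality, the test fails with conditional probability at most $\gamma^{\min(1,\kappa/\lambda_1)}$.

The open sites thus dominate the cluster of $z_0$ in independent site percolation with density as close to one as we wish. Consider a large planar lattice rectangle whose long side is at most a fixed power of its short side. The Peierls contour bound connects any two given sites in it with probability at least $1/2$. Any two sites of $U$ are linked by a bounded chain of such rectangles of sites. By Harris's inequality, a site nearest to $x'$ is open with probability bounded below. The final reserve then joins $x'$ to $\mathcal C$ with probability bounded below. ∎

#### A.2.1 Proof of Proposition 1

Put $w=t/\lceil\sqrt t\rceil$, $t_j=t+jw$ and $U_j=Q(t_{j+1})\setminus Q(t_j)$, for $0\le j<\lceil\sqrt t\rceil$. Add two extra nodes in $Q(t)$. Condition on the graph in $Q(t_j)$, and suppose their components $\mathcal C,\mathcal C'$ in that graph are distinct. Say that they *survive* stage $j$ if both have neighbors in $U_j$ and they remain distinct in $Q(t_{j+1})$.

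Let $M,M'$ be their expected numbers of neighbors in $U_j$, which we may assume positive. Put $m=\min(M,1)$ and $m'=\min(M',1)$. Survival requires two distinct nodes, one adjacent to each component. Its probability is therefore at most $\min(1,M,M',MM')=mm'$.

Independently color each neighbor of $\mathcal C$ in $U_j$ red with probability $m/M$, and each neighbor of $\mathcal C'$ blue with probability $m'/M'$. Let $\Xi$ count ordered pairs of distinct nodes, the first red and the second blue, that are connected inside $U_j$.

The Mecke formula and Lemma 6 give $\mathbb E\Xi\ge cmm'$. Two ordered pairs can overlap in seven patterns, each contributing at most $mm'$, so $\mathbb E\Xi^2\le7mm'$. The components therefore merge with probability at least $c^2mm'/7$. Hence survival has probability at most
$$\min(mm',\,1-c^2mm'/7)\le(1+c^2/7)^{-1}.$$
By the Mecke formula, the expected number of pairs in $Q(t)$ surviving every stage is at most $Ct^{2d}e^{-c'\sqrt t}$. If no edge longer than $w$ has an endpoint in $Q(2t)$, any pair violating the second assertion survives every stage. With (8), this proves the second assertion.

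There are at least $\sqrt t$ disjoint boxes of length $5t$ and width $\sqrt t$ running from well inside $Q(t)$ to outside $Q(4t)$. By Lemma 6 and independence, w.o.p. some path joins $Q(t)$ to the complement of $Q(4t)$. W.o.p. this fact and the second assertion hold at all scales $2^jt$ simultaneously. The paths at consecutive scales are then connected, so they lie in $\mathcal C_\infty$. ∎

#### A.2.2 Proof of Proposition 2

We regularize the graph distance in the spirit of Garet and Marchand [11], and exploit isotropy as in Howard and Newman [16].

Put $\tau=R^{1/(100d)}$ and $b=\tau^{d+1}$. By Proposition 1, (8) and Poisson tail bounds, w.o.p. the following hold throughout $B(0,R^3)$:

- edges have length at most $\tau$, and finite components have diameter at most $\tau$;
- every point is within $\tau$ of $\mathcal C_\infty$;
- $d_G(u,v)\le C\tau^d(1+|Z_u-Z_v|/\tau)$ for $u,v\in\mathcal C_\infty$.

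Let $\bar x$ be the node of $\mathcal C_\infty$ nearest to $x$, and put $T(x,y)=d_G(\bar x,\bar y)$. Its law depends only on $t=|x-y|$. Let $m(t)$ be its least median.

*Concentration.* Let $|y|\le R$. Define $T^*$ as the least cost of a sequence of points from $0$ to $y$ with steps of length at most $\tau$. A step along an edge costs $1$. Any other step is a *jump* and costs $b$. Always $T^*\le bR$, so an optimal sequence has at most $bR$ steps.

On the event above, $|T^*-T(0,y)|\le2b$. One inequality follows by adding two jumps to a geodesic. For the other, extend an optimal sequence to $\bar0$ and $\bar y$, and cut it at its visits to $\mathcal C_\infty$. A piece that is not a single edge consists of $i\ge1$ jumps separated by moves within finite components. Its ends are at most $2i\tau$ apart, so their graph distance is at most $C\tau^d(1+2i)\le ib$.

Attach the points and edge variables to unit cells, so that the cells are independent and each edge is determined by the cells of its endpoints. If $k$ of the cells visited by an optimal sequence are altered, the cost rises by at most $3bk$. Indeed, on entering an altered cell we may jump to the last point of the sequence in that cell, paying at most $b$ each for the entering and leaving steps. Talagrand's inequality gives $|T^*-\operatorname{med}T^*|\le R^{0.55}$ w.o.p. Therefore, uniformly in $|x-y|\le R$,
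$$|T(x,y)-m(|x-y|)|\le R^{0.6}\quad\text{w.o.p.}$$

*Linearity.* Let $s+t=R=|y|$, with $s,t\ge0$. The triangle inequality gives $m(s+t)\le m(s)+m(t)+3R^{0.6}$.

Conversely, a geodesic from $\bar0$ to $\bar y$ comes within $\tau$ of $\partial B(0,s)$, and then or later within $\tau$ of $\partial B(y,t)$. Apply the concentration bound simultaneously to unit nets of these two spheres. This gives $m(s+t)\ge m(s)+m(t)-CR^{0.6}$. Since $m$ is bounded on bounded sets,
$$|m(s+t)-m(s)-m(t)|\le C(1+s+t)^{0.6}\qquad(s,t\ge0).$$
Thus $2^{-j}m(2^jt)$ converges, to a limit within $C(1+t)^{0.6}$ of $m(t)$. The limit is additive and nonnegative, so it equals $\mu t$ for some $\mu\ge0$. Since $m(R)\ge R/\tau-2$, we have $\mu>0$.

A union bound over pairs of lattice points now gives the claimed estimate for all relevant pairs with $|Z_u-Z_v|\le3CR$. If $\hat\delta(u,v)\le CR$, this estimate prevents a geodesic from $u$ to $v$ from visiting the annulus with radii $2CR$ and $3CR$ around $Z_u$. Hence $|Z_u-Z_v|\le2CR$, and this pair is covered too. ∎

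### A.3 Learnability Proofs

#### A.3.1 Proof of Lemma 3

**Step 1: definitions.** We construct the displacement $\xi_R$ together with a symmetric matrix field $h_R$. Both vanish for $R\le2$. Given them, put
$$X^R=Z+\xi_R,\qquad e_R=\hat D_R-D^{X^R},\qquad \rho_R=e_R-J_Zh_R .$$
Form $S_Z$ and $W_Z$, with radius $r$, from the true positions of the nodes whose components have at least $R$ nodes. By Proposition 1, w.o.p. these are exactly the nodes of $\mathcal C_\infty$ throughout $B(0,R^2)$.

Let $H_R(x)=S_Ze_R(x)$ if this is defined and has Frobenius norm at most $R^{-1/4+3a}$. Let $w_R(v)=W_Ze_R(v)$ if this is defined and has norm at most $R^{3/4+3a}$. Otherwise set these quantities to zero.

The table $\hat D_R$ depends only on the marked graph, and all the other operations commute with isometries. Hence $\mathbb EH_R(x)$ is independent of $x$ and invariant under orthogonal conjugation. We may therefore define $c_R$ by
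$$\mathbb EH_R(x)=c_RI. \tag{12}$$
Put $\bar H_R=H_R-c_RI$, and continue the recursion, for $R^+>2$, by
$$\xi_{R^+}(v)=\xi_R(v)+w_R(v)+T_{\varphi_{R^+}}\bar H_R(Z_v),\qquad h_{R^+}=\varphi_{R^+}*\bar H_R. \tag{13}$$

Each $R>2$ ends a sequence $R_0<\dots<R_k=R$ with $R_{j+1}=R_j^+$ and $R_0\le2<R_1$. Consecutive ratios are bounded away from one, so for $\gamma>0$,
$$\sum_{j\le k}R_j^\gamma\le C_\gamma R^\gamma,\qquad \sum_{j\le k}R_j^{-\gamma}\le C_\gamma. \tag{14}$$
In particular, $\bar H_R$, $h_R$ and $g_R:=\bar H_R-h_R$ have depth $CR$. They are uniformly bounded and have mean zero.

Let $\Phi_j=\varphi_{R_{j+1}}*\dots*\varphi_{R_k}$. We have $\Gamma_\Phi+\Phi*\Gamma_{\Phi'}=\Gamma_{\Phi*\Phi'}$, since both sides have compact support and the same Laplacian. Induction in (13) therefore gives the exact formulas
$$h_R=\sum_{j<k}\Phi_j*g_{R_j},\qquad \xi_R(v)=\sum_{j<k}\big(w_{R_j}(v)+T_{\Phi_j}g_{R_j}(Z_v)\big). \tag{15}$$
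We will show that $g_R$, the new noise entering at scale $R$, is smaller than $R^{-d/2}$ by a power of $R$.

**Step 2: first bounds.** For each $\gamma>0$, w.o.p. every ball of radius $R^\gamma$ in $B(0,R^2)$ meets $\mathcal C_\infty$, and every ball of radius $2r$ there has at most $Cr^d$ nodes. Consider any configuration $y$ within distance $\zeta\le R^{0.9}$ of $Z$.

For each unit vector $\alpha$, the affine function $z\mapsto\alpha\cdot(1,(z-x)/r)$ has absolute value at least $c$ on some ball of radius $cr$ inside $B(x,r/2)$. That ball contains at least $cr^dR^{-d\gamma}$ points of $y$. So the least eigenvalue of $A(x)$ is at least $cR^{-d\gamma}$.

Differentiating the formula for $N_v$ now gives $\sum_v|\nabla^iN_v|\prec r^{-i}$ for $i\le2$. Replacing $Z$ by $y$ changes $(\nabla^iN_v)_v$ by $\prec\zeta r^{-i-1}$ in $\ell^1$. Since $\|\nabla\Gamma_{\varphi_{R^+}}\|_{L^1}\le CR^+$, we obtain, uniformly over such $y$ and tables with $|f|\le1$,
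$$S_yf\prec r^{-2},\quad W_yf\prec r^{-1},\quad \Lambda_yf\prec(R^+/r)^2,\quad (\Lambda_y-\Lambda_Z)f\prec(R^+/r)^2\zeta/r. \tag{16}$$

The truncations give deterministic bounds on $w_R$ and $\bar H_R$. Apply Lemma 4 to $\bar H_R$ with $\beta=1/4-3a$, and sum (13) over scales using (14). Markov's inequality with large $q$ gives
$$\xi_{R^+}\prec R^{3/4+3a},\qquad \nabla^ih_{R^+}\prec R^{3/4+3a}(R^+)^{-1-i}\quad(i=0,1),$$
where the second bound uses $d\ge2$. For $a\le1/12$ we have $R^{3/4+3a}\le(R^+)^{3/4-a}$. Hence
$$\xi_R\prec R^{3/4-a},\qquad \nabla^ih_R\prec R^{-1/4-a-i}\quad(i=0,1). \tag{17}$$
The safeguard, Proposition 2 and (17) imply $e_R\prec R^{7/4}$. By (16), $S_Ze_R\prec R^{-1/4+2a}$ and $W_Ze_R\prec R^{3/4+a}$. Thus w.o.p. neither truncation is active in $B(0,R^2)$, for $H_R$ or at nodes of $\mathcal C_\infty$.

We have proved the following statement for $\beta=1/4$:
$$\mathrm P(\beta):\qquad e_R\prec R^{2-\beta},\qquad \nabla h_R\prec R^{-1-\beta}.$$
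This is a statement about all scales at once. We now improve its exponent.

**Step 3: one change of scale.** Assume $\mathrm P(\beta)$ for some $\beta\in[1/4,d/2]$. Constants in exponents below depend only on $d$. Write $X=X^R$.

Consider the chart $y$ used for a pair $u,v\in\mathcal C_\infty$. By Propositions 1 and 2 and (17), w.o.p. Lemma 1 applies to $X$ with $\Omega=B(Z_u,3R^+)$. Formula (5) is invariant under isometries of $y$. We may therefore assume that $\eta=X-y$ satisfies
$$\eta\prec R^{1-\beta+Ca},\qquad\text{and hence}\qquad y-Z\prec R^{3/4+Ca}.$$
The chart contains every node needed for either $\Lambda_y$ or $\Lambda_Z$ at this pair.

The table $D^X-D^y-D^\eta$ has the form in Lemma 2, so $\Lambda_y$ reproduces it. Consequently, at $(u,v)$,
$$\Psi=D^X+\Lambda_ye_R-c_RD^y+\Lambda_yD^\eta-D^\eta.$$
Put $U=\xi_{R^+}-\xi_R$. Since $T_\Phi I=0$ and $J_ZI=D^Z$, equations (4) and (13) give, w.o.p.,
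$$\Lambda_Ze_R-c_RD^Z=2(Z_u-Z_v)\cdot(U_u-U_v)+J_Zh_{R^+}.$$
Expanding $D^{X+U}$ and subtracting yields
$$\begin{aligned}\Psi-D^{X+U}-J_Zh_{R^+}={}&(\Lambda_y-\Lambda_Z)e_R-c_R(D^y-D^Z)+\Lambda_yD^\eta-D^\eta\\&-2(\xi_R(u)-\xi_R(v))\cdot(U_u-U_v)-D^U.\end{aligned} \tag{18}$$

By (16) and $\mathrm P(\beta)$, we have $H_R\prec R^{-\beta+2a}$ and $U\prec R^{1-\beta+Ca}$. Since $H_R$ is bounded, also $c_R\prec R^{-\beta+2a}$. Using $\beta\ge1/4$, every term on the right of (18) is $\prec R^{7/4-\beta+Ca}$. If $a$ is small enough in terms of $d$, this is at most $(R^+)^{2-\beta-3a}$ for all $\beta\in[1/4,d/2]$.

Together with (17) and Proposition 2, this gives $\Psi-\hat\delta^2\prec(R^+)^{7/4-a}$. So w.o.p. the safeguard returns $\Psi$, and the left side of (18) equals $\rho_{R^+}$. We conclude that
$$\rho_R\prec R^{2-\beta-3a}. \tag{19}$$

**Step 4: improving the exponent.** On pairs of nodes within distance $r$ of a point $x$, write
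$$e_R=J_Z[h_R(x)]+J_Z[h_R-h_R(x)]+\rho_R.$$
By Lemma 2, $S_Z$ maps the first term to $h_R(x)$, and $W_Z$ annihilates it. By $\mathrm P(\beta)$ and (19), the other two terms are
$$\prec r^3R^{-1-\beta}+R^{2-\beta-3a}=2R^{2-\beta-3a}.$$
Now (16) gives $H_R-h_R\prec R^{-\beta-a}$. Taking expectations gives the same bound for $c_R$, since $\mathbb Eh_R=0$. Hence
$$g_R\prec R^{-\beta-a},\qquad w_R\prec R^{1-\beta-2a}. \tag{20}$$
Apply (9) to each term of (15). For $i=0,1$ and every $q\ge2$ and $\gamma>0$,
$$\Big\|\sup_{B(0,R)}|\nabla^ih_R|\Big\|_q\le CR^{-d/2-i}\sum_{j<k}R_j^{d/2-\beta-a+\gamma}. \tag{21}$$
By (14), $\nabla^ih_R\prec R^{-\beta'-i}$ with $\beta'=\min(\beta+a,d/2)$. Since $e_R=J_Zh_R+\rho_R$, this and (19) prove $\mathrm P(\beta')$.

**Step 5: conclusion.** After finitely many repetitions, $\mathrm P(d/2)$ holds. Then (19)–(21) hold with $\beta=d/2$. With $\gamma=a/2$, the sum in (21) is bounded. Thus $\sup_{B(0,CR)}|h_R|=O_P(R^{-d/2})$, which with (19) proves (7).

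Finally, (15), (20), the deterministic bound on $w_R$, and (10) bound the left side of (6) by
$$C\sigma(R)\sum_{j<k}R_j^{1-d/2-a/2}\le C\sigma(R).$$
This completes the proof. ∎

#### A.3.2 Proof of Theorem 1

Write $L=\bar L_n$. All statements below hold with probability tending to one.

Always $\hat\delta_n\ge\hat\delta$. For fixed $\gamma>0$ we also have
$$\hat\delta_n(u,v)=|Z_u-Z_v|+o(L)\quad\text{uniformly over }u,v\in\mathcal C_\infty\cap Q((1-\gamma)L). \tag{22}$$
To see this, divide the segment between the nodes into boundedly many pieces of length at most $\gamma L/10$. Choose a node of $\mathcal C_\infty$ within $o(L)$ of each division point. By Proposition 2, the geodesics between consecutive chosen nodes stay inside the window, and their $\hat\delta$-lengths sum to $|Z_u-Z_v|+o(L)$.

Let $f(x)=|B(x,\epsilon_1)\cap Q(1)|/|B(0,\epsilon_1)|$ and $\Omega=\{f\ge3/4\}$. By the Brunn–Minkowski inequality, $f^{1/d}$ is concave on its support. Thus $\Omega$ is a convex body, with $f>3/4$ in its interior. It contains $Q(1-\epsilon_1)$. It lies in the interior of $Q(1)$, since $f\le1/2$ elsewhere.

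Divide the count in the definition of $\mathcal B$ by $\lambda\theta|B(0,\epsilon_1L)|$. By Proposition 2 and the ergodic theorem, the result is at most $f(Z_u/L)+o(1)$, uniformly over observed $u\in\mathcal C_\infty$. By (22), equality holds uniformly when $Z_u/L$ lies in a compact subset of the interior of $Q(1)$. Finite components are too small to meet $\mathcal B$, by Proposition 1.

Hence $\mathcal B$ lies in $\mathcal C_\infty$, contains all its nodes in $Q((1-\epsilon_1)L)$, and is within Hausdorff distance $o(L)$ of $L\Omega$. In particular, $|\mathcal B|\ge(\theta-\epsilon)n$.

Choose $\epsilon_2$ sufficiently small compared with the distance from $\Omega$ to $\partial Q(1)$. By Proposition 2, the graph balls that determine $\hat D_R$ on $\mathcal B$ then lie inside the window. So the table computed from $Y^n$ agrees there with the table computed from $G$.

Let $X=Z+\xi_R$. By (6) with large $q$, we have $\max_{\mathcal B}|\xi_R|=o(L)$. By (22) and (7), Lemma 1 applies to $X$ and $L\Omega$, with bounded $M$ and $E=O_P(R^{2-d/2})$. It gives an isometry $\iota$ with
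$$\max_{i\in\mathcal B}|\iota\hat Z_i-X_i|=O_P(R^{1-d/2})=O_P(1).$$
Cover $Q(2L)$ by $O(n)$ unit balls. Each holds a Poisson number of nodes, so (6) and Cauchy–Schwarz give
$$\mathbb E\sum_{v\in\mathcal C_\infty\cap Q(2L)}|\xi_R(v)|^q\le C_q\,n\,\sigma(n)^q.$$
The moment bound follows. The largest error is then $O_P(n^{1/q}\sigma(n))$ for every $q$, which gives the last assertion. ∎

### A.4 Negative Learnability Results

We prove Theorem 2. Condition on any randomization of the estimator and on $L_n=L$. We may assume $\lambda/2\le n/|Q(L)|\le2\lambda$. Write $s=s_n$, and let
$$A_{ij}=\Big\{\big||\hat Z_i-\hat Z_j|-|Z_i-Z_j|\big|\le2s\Big\}.$$
If one isometry locates both $i$ and $j$ to within $s$, then $A_{ij}$ occurs. Hence
$$\mathbb E\operatorname{Acc}(\hat Z,s)^2\le1/n+\max_{i\ne j}\mathbb P(A_{ij}). \tag{23}$$
Our bounds are uniform over estimators, so it suffices to treat $A=A_{12}$. Put $\hat r(Y^n)=|\hat Z_1-\hat Z_2|$. We use the fact that a spherical shell of width $4s$ covers at most a fraction $Cs/w$ of a cube of side $w$.

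#### A.4.1 Small components

Fix $k$, and let $\mathcal C(1)$ be the component of node 1 in $Y^n$. Let $I$ be a set of $l\le k$ nodes containing 1 but not 2. On $\{\mathcal C(1)=I\}$, the graph $Y^n$ is the disjoint union of its restrictions to $I$ and $I^c$.

Fix the connected graph on $I$, and condition on the positions and edges in $I^c$. This fixes $\hat r$ and $Z_2$. Bound the probability of the edge pattern incident to $I$ by the product of $K$ over a spanning tree of $I$. Integrating the other positions in $I$ gives a factor at most $(C/n)^{l-1}$. Integrating $Z_1$ over the shell defined by $A$ gives at most $Cs/L$.

There are at most $n^{l-1}$ sets $I$ of size $l$. Also $\mathbb P(2\in\mathcal C(1),\,|\mathcal C(1)|\le k)\le k/(n-1)$. Therefore
$$\mathbb P(A,\ |\mathcal C(1)|\le k)\le C_ks/L+k/(n-1)\to0.$$
As in (23), only $o_P(n)$ nodes in components of size at most $k$ are located.

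Every other node has a component of size greater than $k$ in $G$. By the ergodic theorem, the fraction of observed nodes with this property converges to a limit that decreases to $\theta$ as $k\to\infty$. This proves part 1. ∎

#### A.4.2 The resolution for $d\ge3$

Here $s\to0$, and we may assume $s>0$. Partition the window into cubes of side $w\in[\sqrt s,2\sqrt s]$. Let $\bar Y$ be the graph obtained by moving $Z_1$ to the center of its cube, using the same uniform variables to decide the edges. Continuity of translations in $L^1$ gives
$$\mathbb P(\bar Y\ne Y^n)\le2\lambda\sup_{|h|\le\sqrt d\,w}\int\big|K(|z+h|)-K(|z|)\big|\,dz\to0.$$
Given $\bar Y$, $Z_2$ and the cube, $Z_1$ is uniform on that cube. Thus $\mathbb P(A)\le Cs/w+o(1)\to0$, and (23) applies. ∎

#### A.4.3 The resolution for $d=2$

We use a Mermin–Wagner deformation. To leave the graph unchanged, it moves two nodes together whenever their edge is about to appear or disappear. This device is adapted from Richthammer's work on hard disks [25].

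Represent the edges as $Y^n_{ij}=1\{|Z_i-Z_j|<\varrho_{ij}\}$. The thresholds $\varrho_{ij}\in\{-\infty\}\cup[0,\infty)$ are independent, with $\mathbb P(\varrho_{ij}>t)=K(t)$ for almost every $t\ge0$. Define the *slack* of a pair as $\big||Z_i-Z_j|-\varrho_{ij}\big|$. Let $C_t(i)$ be the component of $i$ in the graph of pairs with slack at most $t$.

The link function of this graph at $t=2\delta$ has light tails, and its integral over $\mathbb R^2$ is $O(\delta)$. Fix $\delta$ so that this integral is at most $1/(20\lambda)$, and write $C(i)=C_{2\delta}(i)$.

Counting spanning trees gives $\mathbb P(|C(i)|\ge k\mid Z_i)\le10(e/10)^k$. A path of $k$ steps that travels a distance $t$ has a step of length at least $t/k$. Counting paths therefore gives, for every $m$,
$$\mathbb P\big(\operatorname{diam}C(i)>2t\mid Z_i\big)\le C_m\sum_kk\,10^{-k}(k/t)^m\le C_m't^{-m}.$$
The same bounds hold with node 1 deleted. Put $b=L^{1/4}$. W.o.p. every $C(i)$ has diameter at most $b/4$. Call this event $\mathcal E$.

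*The vector field.* Let $\psi(t)=\min\{1,(2-\log t/\log b)_+\}$, which is 1 on $[0,b]$ and 0 beyond $b^2$. Let $\chi(Z_1,Z_2)\in[0,1]$ be a cutoff with gradient $O(b^{-2})$. It vanishes when $Z_1$ is within $2b^2$ of $Z_2$ or of $\partial Q(L)$, and equals 1 when both distances exceed $3b^2$. Define
$$\psi_i=\frac1\delta\int_0^\delta\min_{j\in C_t(i)}\psi(|Z_j-Z_1|)\,dt,\qquad V_i=\psi_i\,\chi\,\frac{Z_1-Z_2}{|Z_1-Z_2|}.$$
For fixed thresholds, $V=(V_i)$ is a vector field on $Q(L)^n$. We have $V_2=0$, and $V_i=0$ when $Z_i$ is near $\partial Q(L)$. Write $\partial_j$ for the derivative in $Z_j$.

Moving one node by $\eta$ changes each slack by at most $\eta$. The new $C_t(i)$ therefore lies between the old $C_{t-\eta}(i)$ and $C_{t+\eta}(i)$. The integrand defining $\psi_i$ is monotone in $t$, so this changes $\psi_i$ by at most $\eta/\delta$ times the oscillation of the integrand, plus the change in the values of $\psi$. Thus $V$ is Lipschitz, with $|\partial_jV_i|\le C$. On $\mathcal E$, the same reasoning gives, almost everywhere for $i,j\ge3$,
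$$|\partial_jV_i|\le C\,1\{j\in C(i)\}\,\big(1+\operatorname{diam}C(i)\big)\,\frac{1\{b/2\le|Z_i-Z_1|\le2b^2\}}{|Z_i-Z_1|\log b}. \tag{24}$$

*Its divergence is small.* Two integrations by parts, justified by mollifying $V$, give
$$\mathbb E(\operatorname{div}V)^2=\sum_{i,j}\mathbb E\operatorname{tr}(\partial_jV_i\,\partial_iV_j).$$
Terms with an index 2 vanish. On $\mathcal E$, the function $\psi_1$ is locally equal to 1. So $\partial_jV_1=0$ for $j\ge3$, and $|\partial_1V_1|\le Cb^{-2}$. The remaining terms sum to at most $\sum_{i,j\ge3}|\partial_jV_i|^2$.

When the right side of (24) is nonzero on $\mathcal E$, the set $C(i)$ does not contain node 1. It may then be replaced by the component computed without node 1, which is independent of $Z_1$. Integrating first over $Z_1$ and using the tail bounds above gives
$$\mathbb E(\operatorname{div}V)^2\le\frac{C}{\log^2b}\int_{b/2\le|x|\le2b^2}\frac{dx}{|x|^2}+Cb^{-4}+Cn^2\mathbb P(\mathcal E^c)\le\frac C{\log n}.$$

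*Conclusion.* Let $F$ be $|Z_1-Z_2|-\hat r(Y^n)$ truncated to $[-2s,2s]$. For fixed thresholds, $F$ is locally Lipschitz away from the hypersurfaces on which some slack vanishes. If the slack of $i,j$ vanishes, then $C_t(i)=C_t(j)$ for all $t\ge0$, so $V_i=V_j$. Hence $V$ is tangent to each of these hypersurfaces, and integration by parts produces no surface terms:
$$\mathbb E[1_A\chi\psi_1]=\mathbb E[V\cdot\nabla F]=-\mathbb E[F\operatorname{div}V]\le\frac{Cs}{\sqrt{\log n}}.$$
Since $\chi\psi_1$ is nonnegative and equals 1 with probability $1-o(1)$, we obtain $\mathbb P(A)\le Cs/\sqrt{\log n}+o(1)$. With (23), this proves part 2 for $d=2$. ∎
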